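\documentclass{article}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof:} }{\hfill$\Box$\medskip}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Dev}{\mathrm{Dev}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Reconstruction and the relaxation time of the hardcore model on random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Glauber dynamics for the hardcore model on the random $k$-regular graph. For every $k\ge3$ and every fugacity below the reconstruction threshold $\lambda_R$ of the tree, we prove a Poincar\'e inequality whose constant does not depend on the number of vertices $n$, up to a superpolynomially small additive error. A relaxation time of this optimal order was known for $\lambda=O(k^{-1/2})$, whereas $\lambda_R=(\ln k)^{2+o(1)}$. For large $k$ the inequality fails immediately above $\lambda_R$. It follows that the dynamics mixes in $O(n\ln n)$ updates from a warm start, and that an annealed version samples the model in $O(n^{3/2}\ln n)$ updates.
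\end{abstract}

\section{Introduction}

The reconstruction threshold is defined on a tree, but much of its interest comes from sparse random graphs. Physicists predict that it is the point at which the Gibbs measure breaks into clusters, and at which the equilibrium relaxation time of local dynamics diverges~\cite{MM,KMRSZ,MS}. For the hardcore model, Bhatnagar, Sly and Tetali~\cite{BST} located the threshold $\lambda_R(k)$ up to a factor of order $\ln\ln k$. They pointed to its connections with the geometry of independent sets in random graphs and with the speed of the Glauber dynamics.

That reconstruction forces slow relaxation is classical~\cite{BKMP,MS}. In this paper we prove the converse for the hardcore model on random regular graphs. The result holds in every degree, and its proof does not require the value of $\lambda_R$.

\begin{maintheorem}\label{t:main}
Let $k\ge3$ and $0<\lambda<\lambda_R(k)$, and let $\mu$ be the hardcore measure on a uniformly random $k$-regular graph with $n$ vertices. There is $C=C(k,\lambda)$ such that for each fixed $A$, with high probability, every function $f$ of the independent set satisfies
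\begin{equation}\label{e:main}
\Var_\mu(f)\le C\sum_v \mu\big[\Var_\mu(f\mid\sigma_u,\ u\ne v)\big]+e^{-\ln^An}\|f\|_\infty^2 .
\end{equation}
\end{maintheorem}

Without the last term, (\ref{e:main}) would say that the relaxation time is $O(n)$ updates, as for a product measure. With it, (\ref{e:main}) is a \emph{weak Poincar\'e inequality}, which disregards traps of negligible mass. It shows, for example, that every $1$-Lipschitz function of the independent set has variance $O(n)$.

Let $P_s$ be the Glauber dynamics in which each vertex is updated at rate one, so that time $s$ corresponds to $ns$ updates on average.

\begin{maintheorem}\label{t:mix}
In the setting of Theorem~\ref{t:main}, for fixed $B,\epsilon>0$ the following hold with high probability.
\begin{enumerate}[a)]
\item From every initial law $\nu\le n^B\mu$, the dynamics is within $n^{-B}$ of $\mu$ in total variation after $O(n\ln n)$ updates.
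\item For all starting states outside a set of $\mu$-measure $\epsilon$, the dynamics is within $\epsilon$ of $\mu$ after $O(n^2)$ updates.
\item Simulated annealing with single-site updates, started from the empty set, produces a sample within $n^{-B}$ of $\mu$ after $O(n^{3/2}\ln n)$ updates.
\end{enumerate}
\end{maintheorem}

We make no claim about worst-case starting states, and we do not prove that the bound in b) can be lowered to $O(n\ln n)$. The sharpness of the range of $\lambda$ is discussed in Section~\ref{s:cons}.

\subsection{The Hardcore Model}

The hardcore measure gives an independent set $\sigma\in\{0,1\}^V$ probability proportional to $\lambda^{|\sigma|}$. Put $b=k-1$, define $\omega>0$ by $\lambda=\omega(1+\omega)^b$, and let
\[
\pi_1=\frac{\omega}{1+2\omega},\qquad \pi_0=1-\pi_1,\qquad \theta=-\frac{\pi_1}{\pi_0},\qquad \phi(a)=\frac{a-\pi_1}{\sqrt{\pi_0\pi_1}} .
\]
As in~\cite{GSZ}, we embed the model in a family of softened models. For $t\in[0,1]$ and a finite multigraph $G$, set
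\[
K_t(a,a')=1+t\theta\phi(a)\phi(a'),\qquad
w_{G,t}(\sigma)=\prod_v\pi_{\sigma_v}\prod_{uv\in E(G)}K_t(\sigma_u,\sigma_v).
\]
Let $Z_{G,t}$ be the total mass of $w_{G,t}$ and let $\mu_{G,t}=w_{G,t}/Z_{G,t}$. We have $K_t(1,1)=1-t$, and the other entries lie in $[1-\theta^2,2]$. When $G$ is $k$-regular, $\mu_{G,1}$ is the hardcore measure with fugacity $\lambda$.

On the $k$-regular tree $\T$, let $\p_t$ be the stationary Markov model with transition matrix $M_t(a,a')=\pi_{a'}K_t(a,a')$. Its second eigenvalue is $t\theta$.

For a finite vertex set $\Lambda$, let $E_\Lambda$ be conditional expectation given the spins outside $\Lambda$. It is an orthogonal projection in $L^2$. With $\|\cdot\|$ denoting the $L^2$ norm, put
\[
Q_v=I-E_{\{v\}},\qquad H=\sum_vQ_v,\qquad \cE(f)=\sum_v\|Q_vf\|^2,\qquad P_s=e^{-sH}.
\]
The sum in (\ref{e:main}) is $\cE(f)$.

\subsection{The reconstruction problem}

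Run the Markov model on the $b$-ary tree. The \emph{magnetization} $X^{(r)}$ is the conditional mean of $\phi(\sigma_{\rm root})$ given the spins at depth $r$. There is \emph{non-reconstruction} if $X^{(r)}\to0$ in probability. For $t=1$ there is a threshold $\lambda_R$, with non-reconstruction below it and reconstruction above it~\cite{Mossel}. By~\cite{BST,BW},
\[
\frac{(\ln2-o(1))\ln^2k}{2\ln\ln k}\le\lambda_R\le(e+o(1))\ln^2k .
\]
Reconstruction holds when $b\theta^2>1$~\cite{KS}, and $|\theta|$ increases strictly with $\lambda$. Hence $b\theta^2<1$ whenever $\lambda<\lambda_R$.

\subsection{Related Work}

On random regular graphs, Chen, Chen, Chen, Yin and Zhang~\cite{CCCYZ} proved rapid mixing from every state for $\lambda<1/(2\sqrt b-1)$. G\"obel et al.~\cite{GJMPPS} gave a short proof through a Bochner identity. In that method, which goes back to Bakry and \'Emery~\cite{BE}, one proves $\|Hf\|^2\ge\gamma\cE(f)$, here using the least eigenvalue of the graph. To our knowledge no bound of order $n$ on the relaxation time, even in the weak form (\ref{e:main}), was known beyond $\lambda=O(k^{-1/2})$.

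Our proof has three parts. We first derive from non-reconstruction a Poincar\'e inequality for tree-like neighbourhoods in the graph. We then prove $\|Hf\|^2\ge\gamma\cE(f)$, up to a negligible error, by contradiction. The gradients of a sequence of counterexamples have a limit on $\T$, which we expand over finite subtrees in the manner of Hoeffding's decomposition. In this expansion $\|Hf\|^2$ is bounded below by a sum of squares plus one term involving the matrix $1+b\theta^2-\theta A_G$, where $A_G$ is the adjacency matrix. This matrix, known as the Bethe Hessian, is positive by Friedman's theorem and the Kesten--Stigum bound.

That inequality still allows several well separated clusters, each of which relaxes quickly. The third part excludes this. We deform a weakly interacting model into the hardcore model while rewiring the graph, so that the weight of each configuration is a martingale. Errors then add along the deformation instead of multiplying.

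\subsubsection*{Sampling Independent Sets in Random Graphs}

Galanis and Zhang~\cite{GZ} sample the hardcore model throughout non-reconstruction for large $k$, in time $n^{3/2+o_k(1)}$. Their algorithm inserts edges one at a time and is analysed in a planted model, as is the third part of our proof. Galanis, \v Stefankovi\v c and Zhang~\cite{GSZ} reach the threshold for all $k$, and for general spin systems, in time $n^2(\ln n)^{O(1)}$. They anneal along the family $K_t$ with block updates and bound covariances with the energy, which avoids proving that the dynamics mixes. We use one consequence of their work, the lower bound (\ref{e:Z}) on the partition function.

The use of weak Poincar\'e inequalities for annealing is due to Huang, Mohanty, Rajaraman and Wu~\cite{HMRW}. Galanis and \v Stefankovi\v c~\cite{GS} prove such inequalities within ordered phases on random regular graphs. He et al.~\cite{HJLWZ} relate them to well connected cores.

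\subsubsection*{Glauber Dynamics on trees}

On trees, the relation between decay of correlations and the spectral gap was established by Berger, Kenyon, Mossel and Peres~\cite{BKMP} and by Martinelli, Sinclair and Weitz~\cite{MSW}; see~\cite{SZ} for colourings. Lemmas~\ref{l:decay} and~\ref{l:tree} are versions of their estimates. Those arguments proceed from the root downwards, and a regular graph has no such ordering.

\section{Proof of Theorem~\ref{t:main}}

Fix $k$ and $\lambda<\lambda_R$. Positive constants $c,C$ depend only on $k$, $\lambda$ and any subscripts shown. They never depend on $t$. Write $V_\Lambda(f)=\|(I-E_\Lambda)f\|^2$. We use three elementary facts.

First, whatever the other spins are, a vertex has spin $0$ with probability at least $c$. Second, if no edge joins the disjoint sets $\Lambda$ and $\Lambda'$, then $E_\Lambda$ and $E_{\Lambda'}$ commute and $V_{\Lambda\cup\Lambda'}\le V_\Lambda+V_{\Lambda'}$. Third, for any disjoint $U$ and $\Lambda$, the first fact bounds the squared maximal correlation of $\sigma_U$ and $\sigma_\Lambda$, given the other spins, by $1-c^{|U|}$. This gives the first inequality below, and induction gives the second:
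\begin{equation}\label{e:block}
V_{U\cup\Lambda}\le C_{|U|}(V_U+V_\Lambda),\qquad V_\Lambda(f)\le C_{|\Lambda|}\sum_{v\in\Lambda}\|Q_vf\|^2 .
\end{equation}

\begin{lemma}\label{l:decay}
Uniformly in $t\in[0,1]$:
\begin{enumerate}[a)]
\item $\|X^{(r)}\|\le Ce^{-cr}$.
\item $\p_t(|X^{(r)}|>1/j)\le\exp(-e^{cj})$ for all large $j$ and all $r\ge j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_b$ be the magnetizations of the children of the root. By Bayes' rule $X=Y'/Y$, where
\[
Y=\sum_a\pi_a\prod_i(1+t\theta\phi(a)X_i),\qquad Y'=\sum_a\pi_a\phi(a)\prod_i(1+t\theta\phi(a)X_i).
\]
Here $c\le Y\le C$, and $Y$ is the density of the joint law of the $X_i$ with respect to the product of their laws. Both $X$ and $Y'$ equal $t\theta\sum_iX_i+O(\sum_{i<i'}|X_iX_{i'}|)$. The second moment of $X$ is the mean of $XY'$ under the product law. By Cauchy--Schwarz, $a_r=\|X^{(r)}\|$ therefore satisfies $a_{r+1}\le\sqrt b\,|\theta|a_r+Ca_r^2$. For $t=1$ we have $a_r\to0$ and $b\theta^2<1$, which gives a). The model $\p_t$ arises by cutting each edge with probability $1-t$, and revealing the cuts shows that $a_r$ is largest at $t=1$.

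For b), note that $X$ is a Lipschitz function of the $X_i$ and equals $t\theta X_i$ when all the others vanish. So $|X|\le|\theta|X_{(1)}+CX_{(2)}$, where $X_{(1)}\ge X_{(2)}$ are the two largest of the $|X_i|$. We have $X_{(1)}^p\le\sum_i|X_i|^p$ and $X_{(2)}^p\le\sum_{i<i'}|X_iX_{i'}|^{p/2}$. Hence there are $p_0$ and $\theta'<1$ such that the $L^p$ norms satisfy
\[
a_{r+1}(p)\le\theta'a_r(p)+Ca_r(p/2),\qquad p\ge p_0 .
\]
By a) and boundedness, $a_r(p_0)\le C\rho^r$ for some $\rho\in(\theta',1)$. Induction gives $a_r(2^ip_0)\le C^{i+1}\rho^r$. Now apply Markov's inequality with $i$ a small multiple of $j$.
\end{proof}

\subsubsection*{Variance on a finite tree}

Let $\cT$ be a finite induced rooted subtree of a $k$-regular graph, whose root has a designated parent outside $\cT$. Condition on all spins outside $\cT$. Write $|z|$ for the depth of $z$ and $\cT_z$ for the subtree at $z$. The \emph{message} $X_z$ is the mean of $\phi(\sigma_z)$ in the model on $\cT_z$ with the edge from $z$ to its parent removed. Set
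\[
d_z=d_z(f)=\|(E_{\cT_z\setminus z}-E_{\cT_z})f\|^2 .
\]
Call $z$ \emph{regular} if its descendants within distance $\ell$ form a complete $b$-ary tree and those at distance $\ell$ have messages of modulus at most $\delta$.

\begin{lemma}\label{l:tree}
There are constants $\ell$, $\delta>0$ and $\alpha<1$ for which the following hold.
\begin{enumerate}[a)]
\item $V_\cT(f)\le\sum_zd_z$. If $\cT_z$ has $h$ levels, then $\sum_{y\in\cT_z}d_y\le C^h\sum_{y\in\cT_z}\|Q_yf\|^2$.
\item For $a\in\{\alpha^2,1\}$,
\[
\sum_za^{|z|}d_z\le C\sum_za^{|z|}\|Q_zf\|^2+2\sum_{z\ \rm irregular}a^{|z|}d_z .
\]
\item If at most $s$ irregular vertices have $d_z\ne0$, then $V_\cT(f)\le C_s\sum_z\|Q_zf\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $z$, and let $\Pi^i$ average over the descendants of $z$ at distance at least $i$. Subtrees rooted at the same level are conditionally independent, so $\|(\Pi^{i+1}-\Pi^i)f\|^2$ is at most the sum of $d_y$ over the descendants at distance $i$. Summing over $i$ gives the first claim of a).

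Let $E$ average over the descendants at distance less than $l$, including $z$. Let $\rho_l$ be the maximal correlation of $\sigma_z$ with the spins $l$ levels below it, maximized over the spin of the parent. Put $g=(\Pi^{l+1}-\Pi^0)f$ and apply $\Pi^1-\Pi^0$ to $g=(I-E)g+Eg$. The operator $E$ commutes with $\Pi^{l+1}$, and $Eg$ is centred and depends within $\cT_z$ only on level $l$. Hence
\begin{equation}\label{e:rec}
\sqrt{d_z}\le\|(I-E)f\|+\rho_l\Big(\sum_{y\in\cT_z:\ d(y,z)\le l}d_y\Big)^{1/2}.
\end{equation}
All children of $z$ in $\cT$ have spin $0$ with probability at least $c$, whatever $\sigma_z$ is. So $\rho_1\le1-c$, and
\begin{equation}\label{e:crude}
d_z\le C\|Q_zf\|^2+C\sum_{y\ {\rm child\ of}\ z}d_y .
\end{equation}
Iterating this completes a).

Under $\p_t$, given parent spin $a$, the posterior probability that $\sigma_z=1$ is
\[
M_t(a,1)\,\frac{1+\phi(1)X^{(l)}}{1+t\theta\phi(a)X^{(l)}} .
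\]
The denominator is at least $c$, and the conditioned law of the subtree has bounded density with respect to $\p_t$. Thus $\rho_l^2\le C\|X^{(l)}\|^2$ under $\p_t$. Choose $\ell$ so that this is at most $1/(16(\ell+1))$ for $l=\ell$.

At a regular vertex, the law of the first $\ell+1$ levels has density $1+O_\ell(\delta)$ with respect to the Markov model. Moreover $1-\rho_\ell^2$ is the ratio of two minimal mean square errors in predicting $\sigma_z$. So for small $\delta$ we have $\rho_\ell^2\le1/(8(\ell+1))$ at regular vertices. Take $\alpha^{2\ell}=1/2$, square (\ref{e:rec}), use (\ref{e:block}), and sum over regular $z$ with weights $a^{|z|}$. The last terms contribute at most $\frac12\sum_ya^{|y|}d_y$, which proves b).

For c), combine (\ref{e:crude}) with b) for the subtrees at the children of $z$. This bounds $d_z$ by $C\sum_y\|Q_yf\|^2$ plus $C$ times the sum of $d_y$ over irregular $y$ strictly below $z$. Induct upwards over the $s$ irregular vertices, and then use b) and a).
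\end{proof}

\subsubsection*{A local Poincar\'e inequality}

A frozen boundary creates irregular vertices near the bottom of the tree, and their effect is not bounded uniformly in the depth. The next lemma removes this loss by using gradients from further down in the graph.

Let $G$ be a $k$-regular multigraph on $n$ vertices and let $\mu=\mu_{G,t}$. Put
\[
j=\lceil(\ln n)^{1/3}\rceil,\qquad L=C_0j,\qquad R_n=(\ln n)^{9/10},
\]
where $C_0$ is a large integer. Call $G$ \emph{tangle-free} if every ball of radius $R_n$ contains at most one cycle. If the first $r$ levels beyond a directed edge form a $b$-ary tree, we can evaluate $X^{(r)}$ there. Let $\Bad$ be the set of configurations for which one of these values, with $j\le r\le2L+1$, exceeds $1/j$ in modulus.

Suppose that $G$ is tangle-free. Run a breadth-first search to depth $R_n/4$ from a vertex, or from a cycle of bounded length. In the first case at most one edge lies outside the search tree; call it the \emph{extra edge}. In the second case there is none apart from the cycle. Let $T_y(h)$ be the first $h$ levels of descendants of $y$, starting with $y$. Call $y$ \emph{clean} if $T_y(2L+2)$ does not meet the extra edge. Each level has at most two vertices that are not clean. For a function $\zeta$, write $\err=C\|\zeta\|_\infty^2\mu(\Bad)$.

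\begin{lemma}\label{l:local}
For large $n$ the following hold at vertices other than the source of the search.
\begin{enumerate}[a)]
\item If $w$ is clean and $\cT=T_w(L+1)$, then
\[
\|(E_{\cT\setminus w}-E_\cT)\zeta\|^2\le C\sum_{z\in\cT}\alpha^{d(w,z)}\|Q_z\zeta\|^2+\err .
\]
\item Fix $s\ge1$. Suppose that $y$ is clean and $h\le L$, or that $h$ is fixed and $T_y(h+1)$ does not meet the extra edge. Then there is a function $\zeta'$, not depending on the spins in $T_y(h)$, such that
\[
\|\zeta-\zeta'\|^2\le C_s\!\!\sum_{z\in T_y(h+L+1)}\!\!\alpha^{(d(y,z)-h)_+}\|Q_z\zeta\|^2+\frac1{s+1}\sum_{y'}V_{T_{y'}(L)}(\zeta)+\err .
\]
Here $y'$ runs over the descendants of $y$ at distance $h+1$. For fixed $h$ we also have $\|\one_{\mathcal A}\zeta'\|^2\le C_s\p_t(\mathcal A)\|\zeta\|^2$ for every event $\mathcal A$ determined by the spins in $T_y(h)$.
\item For each fixed level $m\ge1$,
\[
\sum_{y\ {\rm at\ level}\ m}V_{T_y(L)}(\zeta)\le C\sum_z\|Q_z\zeta\|^2+C\|\zeta\|^2+n\cdot\err ,
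\]
where $z$ runs over the searched vertices and $C$ does not depend on $m$. The term $C\|\zeta\|^2$ is absent if there is no extra edge.
\end{enumerate}
\end{lemma}

\begin{proof}
The messages used below are determined by the spins just beneath the tree in question. We condition on these spins. The event that a message at height at least $j$ exceeds $1/j$ in modulus is contained in $\Bad$ and accounts for the term $\err$. On that event we take $\zeta'=0$.

For a), the irregular vertices lie in the last $j+\ell$ levels. Apply Lemma~\ref{l:tree}b) with $a=\alpha^2$. By Lemma~\ref{l:tree}a), the irregular vertices contribute at most $\alpha^{2(L-j-\ell)}C^{j+\ell}\sum_z\|Q_z\zeta\|^2$. The prefactor is at most $\alpha^L$ if $C_0$ is large.

For b), first let $y$ be clean. Call the descendants at distance $h$ \emph{buffer} vertices. The projections $E_{T_{y'}(L)}$ commute with each other and with $Q_z$ for $z\in T_y(h)$. Decompose $\zeta$ orthogonally as $\sum_A\zeta_A$, where $A$ runs over sets of vertices $y'$ and
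\[
\zeta_A=\prod_{y'\in A}(I-E_{T_{y'}(L)})\prod_{y'\notin A}E_{T_{y'}(L)}\,\zeta .
\]
Since $\sum_A|A|\,\|\zeta_A\|^2=\sum_{y'}V_{T_{y'}(L)}(\zeta)$, the terms with $|A|>s$ are covered by the middle term of the claim.

For $|A|\le s$, freeze the buffer vertices that have a child in $A$. Let $\Lambda_A$ be $T_y(h+L+1)$ without these vertices and their descendants, and put
\[
\zeta'=\sum_{|A|\le s}E_{\Lambda_A}\zeta_A .
\]
The function $E_{\Lambda_A}\zeta_A$ lies in the same joint eigenspace as $\zeta_A$. It therefore remains to bound $\sum_{|A|\le s}V_{\Lambda_A}(\zeta_A)$.

The spins along a path form a Markov chain that moves to $0$ with probability at least $c$ at each step. So freezing a vertex changes the message at its $i$th ancestor by at most $C(1-c)^i$. Hence $\Lambda_A$ has at most $C_s$ irregular vertices at depth at most $h$. Below that depth $d_z(\zeta_A)$ and $Q_z\zeta_A$ vanish on $\Lambda_A$. Lemma~\ref{l:tree}c) gives $V_{\Lambda_A}(\zeta_A)\le C_s\sum_{z\in\Lambda_A}\|Q_z\zeta_A\|^2$.

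Now sum over $A$. A vertex $z\in T_y(h)$ contributes at most $\|Q_z\zeta\|^2$. A buffer vertex $w$ occurs only when it has no child in $A$, and $Q_w$ commutes with the projections below the other buffer vertices. With $\cT=T_w(L+1)$, it therefore contributes at most
\[
\|Q_wE_{\cT\setminus w}\zeta\|^2\le\|(E_{\cT\setminus w}-E_\cT)\zeta\|^2,
\]
which is bounded by a).

When $h$ is fixed and $y$ is not clean, we always freeze the at most two unclean buffer vertices and omit their children from the decomposition. The other buffer vertices, boundedly many, have messages $o(1)$. If the frozen ones also sent message $0$, all messages above them would be $o(1)$. The same argument therefore applies.

Finally let $h$ be fixed. Given the spins outside $\Lambda_A$, the law on $T_y(h)$ is the Markov model reweighted by $1+o(1)$ and by at most $s+3$ factors $K_t$. The normalizing constant is at least $1/C_s$, as one sees by setting the affected spins to $0$. So $\mathcal A$ has conditional probability at most $C_s\p_t(\mathcal A)$. Multiplication by $\one_{\mathcal A}$ preserves the joint eigenspaces, and the last claim of b) follows.

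For c), let $N_m$ be the left side. Use b) with $h=L$ and $s=1$ at clean vertices, and the bound $\|\zeta\|^2$ at the others. This gives
\[
N_m\le C\sum_{z\ {\rm at\ levels}\ m,\dots,m+2L}\|Q_z\zeta\|^2+2\|\zeta\|^2+\tfrac12N_{m+L+1},
\]
plus $\err$ for each vertex at level $m$. By Lemma~\ref{l:tree}a) we always have $N_{m'}\le C^L\sum_z\|Q_z\zeta\|^2+2\|\zeta\|^2$. After $O(L)$ iterations the factor $C^L$ is cancelled, and we have reached depth $O(L^2)=o(R_n)$.
\end{proof}

These estimates pass to $\T$. For a directed edge $(p,x)$, let $\T_x$ be the branch at $x$ that avoids $p$, and let $O_x=\T\setminus\T_x$. On $L^2(\p_t)$ define the projection
\[
D_x\zeta=\E[\zeta\mid\sigma_x,\sigma_{O_x}]-\E[\zeta\mid\sigma_{O_x}].
\]
Then for every $\zeta\in L^2(\p_t)$,
\begin{equation}\label{e:inf}
\|D_x\zeta\|^2\le C\sum_{z\in\T_x}\alpha^{d(x,z)}\|Q_z\zeta\|^2,\qquad
\|\zeta-\E[\zeta\mid\sigma_{O_x}]\|^2\le C\sum_{z\in\T_x}\|Q_z\zeta\|^2 .
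\end{equation}
Indeed, for bounded $\zeta$, run the proofs of a) and c) inside $\T_x$ and let $j\to\infty$. Only $b^{O(L^2)}$ messages are involved, so the errors vanish by Lemma~\ref{l:decay}b). Non-reconstruction shows that $E_{T_x(L)}\to\E[\,\cdot\mid\sigma_{O_x}]$ on functions of finitely many spins, and hence strongly. Truncating $\zeta$ does not increase $\|Q_z\zeta\|$, so boundedness can be dropped. Summing over coordinates, (\ref{e:inf}) also holds for functions with values in a Hilbert space.

\subsubsection*{Decay of the Dirichlet form}

Call $G$ \emph{admissible} if it is tangle-free and its least adjacency eigenvalue is at least $-2\sqrt b-\epsilon_0$. The following deterministic statement is the main step.

\begin{proposition}\label{p:bochner}
There are $\gamma,\epsilon_0>0$ such that for all large $n$, all admissible $G$, all $t\in[0,1]$ and all $f$,
\[
\|Hf\|^2\ge\gamma\,\cE(f)-n^3\mu(\Bad)\|f\|_\infty^2 .
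\]
\end{proposition}

Suppose not. Then there is a sequence of counterexamples $(G_n,t_n,f_n)$ with $n\to\infty$, with least eigenvalue at least $-2\sqrt b-o(1)$, and with
\[
\cE(f)=1,\qquad\|Hf\|\to0,\qquad n^3\mu(\Bad)\|f\|_\infty^2\to0 .
\]
By the last condition, the error terms of Lemma~\ref{l:local} sum to $o(1)$ in every application below. Limits in $n$ are taken along a fixed nonprincipal ultrafilter. Let $t=\lim t_n$.

Put $\xi_v=Q_vf$ and $f_\Lambda=(I-E_\Lambda)f$. If $d(v,w)\ge2$, then
\begin{equation}\label{e:far}
\ip{\xi_v}{\xi_w}=\|Q_w\xi_v\|^2\ge0 .
\end{equation}
Expanding $\|Hf\|^2=\sum_{v,w}\ip{\xi_v}{\xi_w}$ therefore gives
\begin{equation}\label{e:hess}
\sum_v\cE(\xi_v)\le C .
\end{equation}
We first show that the gradient cannot concentrate near short cycles or, when $t=1$, near violated edges. For an edge $e$ that is not a loop, let $J_e$ be the indicator that both its ends are occupied.

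\begin{lemma}\label{l:defects}
Fix $r$ and $r_0$.
\begin{enumerate}[a)]
\item The sum of $\|\xi_w\|^2$ over vertices $w$ within distance $r$ of a cycle of length at most $r_0$ tends to $0$.
\item If $t=1$, the sum of $\|J_e\xi_w\|^2$ over pairs with $d(e,w)\le r$ tends to $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda=\Lambda_r$ be the set in a) and let $\Gamma_r=\Lambda_{r+1}\setminus\Lambda_r$. The searches from distinct short cycles are disjoint. By (\ref{e:block}) and Lemma~\ref{l:local}c), we have $\lim\|f_\Lambda\|\le C_{r_0}$ uniformly in $r$.

In $\ip{Hf}{f_\Lambda}=\sum_w\ip{\xi_w}{f_\Lambda}$, a vertex of $\Lambda$ contributes $\|\xi_w\|^2$, and a vertex outside $\Lambda\cup\Gamma_r$ contributes a nonnegative amount. Since $\Gamma_r$ is an independent set, (\ref{e:far}) gives
\[
\lim\sum_{w\in\Lambda_r}\|\xi_w\|^2\le C_{r_0}\lim\Big\|\sum_{w\in\Gamma_r}\xi_w\Big\|\le C_{r_0}\Big(\lim\sum_{w\in\Gamma_r}\cE(\xi_w)\Big)^{1/2}.
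\]
By (\ref{e:hess}) the right side tends to $0$ as $r\to\infty$. The left side increases with $r$, which proves a).

For b), let $v\in e$. The operator $J_eE_{\{v\}}$ has norm $O(\sqrt{1-t_n})$. So $J_eQ_v-J_e$ and all commutators of $J_e$ with the $Q_w$ tend to $0$ in norm. With $\Lambda=\{v,w\}$ we get
\begin{equation}\label{e:J}
J_eQ_v\xi_w\approx J_e\xi_w=J_eQ_wf_\Lambda\approx Q_wJ_ef_\Lambda\approx Q_wJ_e\xi_v .
\end{equation}
By (\ref{e:block}), the squared errors sum to $o(1)$ over triples $(v,e,w)$ at bounded distance.

Put $u_v=Q_v\sum_{e\ni v}J_e\xi_v$. For $d(v,w)\ge2$ we have $\ip{u_v}{u_w}=\ip{Q_wu_v}{Q_vu_w}$, so $\|\sum_vu_v\|\le C$ by (\ref{e:hess}). Hence
\[
o(1)=\Big\langle Hf,\sum_vu_v\Big\rangle=\sum_{v,\,e\ni v}\ \sum_w\ip{J_eQ_v\xi_w}{J_e\xi_v}.
\]
The terms with $d(v,w)\ge2$ are nonnegative. By (\ref{e:J}), so are those with $d(v,w)=1$, up to a total error $o(1)$. The terms with $w=v$ sum to $\sum\|J_e\xi_v\|^2$, which must therefore tend to $0$. Now b) follows from (\ref{e:J}).
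\end{proof}

\subsubsection*{The limiting gradient}

Fix $o\in\T$ and let $B_r$ be the ball of radius $r$ about it. Consider the covering maps from $\T$ to $G_n$. Give them the measure under which the image of $o$ has counting measure and the rest of the map is uniform. This measure is invariant under the automorphisms of $\T$.

Take the Hilbert space ultraproduct of the spaces of square integrable functions of a covering map and a configuration. Its elements are bounded sequences modulo null sequences, with the limiting inner product. Let $\cH$ be the closed subspace of sequences that, for every $r$, have vanishing norm on the maps that do not embed $B_r$ as an induced subgraph.

Through the covering map, the operators $E_\Lambda$ for finite $\Lambda\subset\T$ act on $\cH$. So does multiplication by a \emph{local} function, meaning one that depends on finitely many spins. These operators obey the same relations as on the tree with parameter $t$, and the automorphisms of $\T$ act unitarily. By Lemma~\ref{l:defects}a), the vectors $\xi_x$ for $x\in\T$ and $f_\Lambda$ for finite $\Lambda\subset\T$ belong to $\cH$. They are \emph{equivariant}, that is, permuted by the automorphisms in the obvious way.

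Let $h_r=\sum_{d(o,w)=r}\|Q_w\xi_o\|^2$. From (\ref{e:far}), (\ref{e:hess}) and $\|Hf\|\to0$ we obtain
\begin{equation}\label{e:limit}
\|\xi_o\|=1,\qquad\sum_rh_r<\infty,\qquad\sum_{w\in\T}\ip{\xi_o}{\xi_w}\le0 .
\end{equation}

The vector $\xi_o$ may depend on spins whose distance from $o$ tends to infinity. We now show that this dependence separates from the dependence on nearby spins. Let $\Pi$ be the strong limit of the decreasing projections $E_{B_R}$, and let
\[
\cK=\{g\in\cH:\ \Pi(\psi g)=\E[\psi]\,g\ \hbox{ for all local }\psi\},
\]
where $\E$ refers to $\p_t$. This is a closed subspace, invariant under automorphisms, and each $E_\Lambda$ fixes its elements. For $g,g'\in\cK$ we have $\ip{\psi g}{\psi'g'}=\E[\psi\psi']\ip g{g'}$ and $E_\Lambda(\psi g)=(E_\Lambda\psi)g$. So the closed span of the vectors $\psi g$ is a copy of $L^2(\p_t;\cK)$, on which the $E_\Lambda$ act in the usual way.

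\begin{lemma}\label{l:normal}
All the vectors $\xi_x$ and $f_\Lambda$ lie in $L^2(\p_t;\cK)$.
\end{lemma}

\begin{proof}
Fix $m<R$ and $s$. At each vertex $v$ of $G_n$ whose ball of radius $R+3$ is a tree, apply Lemma~\ref{l:local}b) to $\zeta=\xi_v$, with $h=R-m+1$ and with each $y$ at distance $m+1$ from $v$. Sum over $y$ and $v$, and bound the middle term by Lemma~\ref{l:local}c) and (\ref{e:hess}). In the limit, the sum of the errors $\|\zeta-\zeta'\|^2$ is at most $C_s\sum_{r>m}h_r+C/s$. For a suitable $s=s(m)$ this is at most some $\epsilon_m\to0$, uniformly in $R$. Consequently
\begin{equation}\label{e:N1}
\|(I-E_{B_R\setminus B_m})\xi_o\|^2\le\epsilon_m .
\end{equation}

Let $X_y$ be the magnetization of $y$ computed from level $R+1$. The last claim of Lemma~\ref{l:local}b) and Lemma~\ref{l:decay}a) give, for each $\delta'>0$,
\[
\limsup_{R\to\infty}\sum_y\|\one\{|X_y|>\delta'\}\xi_o\|^2\le2\epsilon_m .
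\]
If $\psi$ depends only on $B_m$, then $|E_{B_R}\psi-\E\psi|\le C_m\|\psi\|_\infty\max_y|X_y|$. Letting $R\to\infty$, then $\delta'\to0$, then $m\to\infty$, we obtain for every local $\psi$
\begin{equation}\label{e:N2}
\lim_{R\to\infty}\|(E_{B_R}\psi-\E\psi)\,\xi_o\|=0 .
\end{equation}

For a configuration $\tau$ on $B_m$, let $g_\tau=\Pi(\one_\tau\xi_o)=\lim_RE_{B_R}(\one_\tau\xi_o)$. Multiplication by $E_{B_R}\psi$ commutes with $E_{B_R}$, so (\ref{e:N2}) also holds with $g_\tau$ in place of $\xi_o$. Hence $g_\tau\in\cK$. Next,
\[
\one_\tau E_{B_R}(\one_\tau\xi_o)=(E_{B_R}\one_\tau)\,\one_\tau E_{B_R\setminus B_m}\xi_o .
\]
Letting $R\to\infty$ and using (\ref{e:N2}) gives $\one_\tau g_\tau=\p_t(\tau)\one_\tau\xi^{(m)}$, where $\xi^{(m)}=\lim_RE_{B_R\setminus B_m}\xi_o$. If $\p_t(\tau)=0$, then $t=1$ and $\one_\tau\xi^{(m)}=0$ by Lemma~\ref{l:defects}b). Thus $\xi^{(m)}\in L^2(\p_t;\cK)$, and $\xi^{(m)}\to\xi_o$ by (\ref{e:N1}).

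Finally let $H_\Lambda=\sum_{x\in\Lambda}Q_x$. By (\ref{e:block}), $f-(I-H_\Lambda/|\Lambda|)^if$ converges to $f_\Lambda$ as $i\to\infty$, uniformly in $n$. Each approximation is a polynomial in the $Q_x$ applied to $\sum_{x\in\Lambda}\xi_x$.
\end{proof}

\subsubsection*{Expansion over subtrees}

We now work in $L^2(\p_t;\cK)$, and local functions take values in $\cK$. Write $\phi_x=\phi(\sigma_x)$. For a finite subtree $S$ with $|S|\ge2$, let $\mathcal L_S$ be the space of functions of $\sigma_S$ that are orthogonal to all functions of $\sigma_{S\setminus x}$, for each leaf $x$ of $S$. Let $\Pi_S$ be the projection onto $\mathcal L_S$.

By the Markov property, $\mathcal L_S$ lies in the range of $D_x$ for each leaf $x$, directed away from $S$. A subtree $S'$ that does not contain $S$ misses the branch $\T_x$ at some leaf $x$ of $S$. So $\mathcal L_S$ is orthogonal to all functions of $\sigma_{S'}$. By induction on the size of a finite subtree $\Lambda$, we get the orthogonal decomposition
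\begin{equation}\label{e:hoeff}
L^2(\sigma_\Lambda;\cK)=\cK\ \oplus\ \Big(\sum_{x\in\Lambda}\phi_x\cK\Big)\ \oplus\ \bigoplus_{S\subset\Lambda}\mathcal L_S .
\end{equation}
The function $f$ itself has no limit. The next lemma shows that it nevertheless has components in this decomposition, with finite squared norm per vertex.

\begin{lemma}\label{l:expand}
There are equivariant families $F_S\in\mathcal L_S$ and $g_x\in\cK$ such that $\sum_{S\ni o}\|F_S\|^2/|S|<\infty$ and, for every local $u$ with $Q_ou=u$,
\[
\ip{\xi_o}u=\sum_{S\ni o}\ip{F_S}u+\ip{\phi_og_o}u .
\]
\end{lemma}

\begin{proof}
Fix a directed edge $(p,x)$. By equivariance, $\|Q_w\xi_z\|^2=h_r/(kb^{r-1})$ when $d(z,w)=r\ge1$. There are $b^i$ vertices of $\T_x$ at distance $i$ from $x$, and $b^l$ vertices of $O_x$ at distance $l$ from $p$. Hence
\begin{equation}\label{e:sum}
\sum_{z\in\T_x}\alpha^{d(x,z)}\sum_{w\in O_x}\|Q_w\xi_z\|^2\le\sum_{i,l\ge0}\alpha^ih_{i+l+1}<\infty .
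\end{equation}
Let $\Lambda$ increase to $O_x\setminus\{p\}$. For $z\in\T_x$, the vector $Q_zf_\Lambda=(I-E_\Lambda)\xi_z$ converges. By the second inequality in (\ref{e:inf}), its squared norm is at most $C\sum_{w\in O_x}\|Q_w\xi_z\|^2$. So the first inequality in (\ref{e:inf}), together with (\ref{e:sum}) and dominated convergence, shows that
\[
\eta_x=\lim_\Lambda D_xf_\Lambda
\]
exists. It is orthogonal to all functions of $(\sigma_p,\sigma_x)$, and
\begin{equation}\label{e:eta}
Q_w\eta_x=D_x\xi_w\qquad\hbox{for }w\in O_x\setminus\{p\}.
\end{equation}

We claim that $D_y\eta_x=D_x\eta_y$ whenever $\T_x$ and $\T_y$ are disjoint and not adjacent. By (\ref{e:inf}) there is a bounded operator $\mathcal R_x$ on families indexed by $z\in\T_x$, with weights $\alpha^{d(x,z)}$, such that $\mathcal R_x(Q_z\zeta)_z=D_x\zeta$. Construct it on the branch alone, separately for each value of the parent spin. It then acts only on the variables in $\T_x$. The two branches are independent given the remaining spins, so $\mathcal R_x$ and $\mathcal R_y$ act on different tensor factors. By (\ref{e:eta}),
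\[
D_y\eta_x=(\mathcal R_x\otimes\mathcal R_y)\,(Q_z\xi_w)_{z\in\T_x,\,w\in\T_y}.
\]
We have $Q_z\xi_w=Q_w\xi_z$, and this array has finite weighted norm by (\ref{e:sum}). The expression is thus symmetric in $x$ and $y$, which proves the claim.

For $|S|\ge3$ define $F_S=\Pi_S\eta_x$, where $x$ is a leaf of $S$. Since $\Pi_S=\Pi_SD_y$ for every leaf $y$, the claim shows that the choice of $x$ does not matter. An automorphism invariant function of two vertices of $\T$ is symmetric; this is the mass transport principle. It gives
\[
\sum_{S\ni o}\frac{\|F_S\|^2}{|S|}\le\sum_{S:\ o\ {\rm is\ a\ leaf\ of}\ S}\|F_S\|^2\le k\|\eta_x\|^2<\infty ,
\]
where the sums are over $|S|\ge3$.

Now consider the linear functional on local functions
\begin{equation}\label{e:functional}
\chi\mapsto\ip{\xi_w}\chi-\sum_{|S|\ge3}\ip{F_S}{Q_w\chi}.
\end{equation}
Suppose that $\chi=D_x\chi$ with $w\in O_x\setminus\{p\}$. Then $Q_w\chi$ is also in the range of $D_x$. By (\ref{e:hoeff}), it is a function of $(\sigma_p,\sigma_x)$ plus components in spaces $\mathcal L_S$ for which $|S|\ge3$ and $x$ is a leaf. By (\ref{e:eta}) we have $\ip{\xi_w}\chi=\ip{\eta_x}{Q_w\chi}$, so the functional vanishes on $\chi$.

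Removing leaves one at a time shows that such $\chi$ span the local functions with zero conditional mean given the spins of $w$ and its neighbours. So (\ref{e:functional}) is represented by a function $\xi'_w$ of these spins, with $Q_w\xi'_w=\xi'_w$.

If $t=1$, every such function is of the form $(Q_w\sigma_w)g'_w$ with $g'_w\in\cK$. If $t<1$, all configurations have positive probability, and we consider
\[
\Psi=\E[f_{B_1}\mid\sigma_{B_2}]-\sum_{S\subset B_2,\ |S|\ge3}F_S .
\]
It satisfies $Q_w\Psi=\xi'_w$ for $w\in B_1$. So its discrete derivative in $\sigma_w$ depends only on the neighbours of $w$. Hence the only monomials containing $\sigma_o$ in its multilinear expansion are $\sigma_o$ and $\sigma_o\sigma_p$ with $p\sim o$. This gives
\[
\xi'_o=Q_o\Big(\sigma_og'_o+\sum_{p\sim o}\sigma_o\sigma_pg'_{op}\Big).
\]
The coefficient $g'_{op}$ is determined by either $\xi'_o$ or $\xi'_p$, so the coefficients are symmetric and equivariant. In both cases, decompose the vertex and edge terms by (\ref{e:hoeff}). This defines $g_x$, and $F_S$ for $|S|=2$.
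\end{proof}

\noindent{\bf Proof of Proposition~\ref{p:bochner}:}
For an equivariant family $u=(u_x)$ with $Q_xu_x=u_x$, put $q(u)=\sum_w\ip{u_o}{u_w}$. For two such families and $d(o,w)\ge2$,
\[
|\ip{u_o}{u'_w}|=|\ip{Q_wu_o}{Q_ou'_w}|\le\|Q_wu_o\|\,\|Q_wu'_o\| .
\]
So $q$ is continuous in the norm $\cE(u_o)^{1/2}$.

Let $u_x$ be the conditional mean of $\xi_x$ given the spins within distance $r\ge1$ of $x$. For $d(o,w)<r$ we have $Q_wu_o=\E[Q_w\xi_o\mid\sigma_{B_r}]$, and for $d(o,w)>r$ we have $Q_wu_o=0$. For $d(o,w)=r$ we have $\|Q_wu_o\|\le\|D_w\xi_o\|$, and by (\ref{e:inf}) the squares of these sum to at most $C\sum_{i\ge r}h_i$. Therefore $\cE(u_o-\xi_o)\to0$ as $r\to\infty$, and $q(u)\to q(\xi)\le0$ by (\ref{e:limit}).

We compute $q(u)$ from (\ref{e:hoeff}) with $\Lambda=B_r$. Put
\[
U_S=\sum_{w\in S}\Pi_Su_w,\qquad c_x=\E[\phi_xu_x]=\E[\phi_x\xi_x]\in\cK .
\]
The vector $u_w$ is orthogonal to every function that does not depend on $\sigma_w$. With $\vartheta=t\theta$, the Gram matrix of the $\phi_x$ is $(\vartheta^{d(x,y)})$. Row $o$ of its inverse has entry $(1+b\vartheta^2)/(1-\vartheta^2)$ at $o$, entry $-\vartheta/(1-\vartheta^2)$ at each neighbour of $o$, and zeros elsewhere. Mass transport gives $\sum_{S\ni o}\ip{U_S}{u_o}=\sum_{S\ni o}\|U_S\|^2/|S|$. Hence
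\begin{equation}\label{e:q}
q(u)=\sum_{S\ni o}\frac{\|U_S\|^2}{|S|}+\frac{(1+b\vartheta^2)\|c_o\|^2+|\vartheta|\sum_{p\sim o}\ip{c_o}{c_p}}{1-\vartheta^2}.
\end{equation}

The vector $c_o$ is the limit of $E_{B_R}(\phi_o\xi_o)$, which depends on the covering map only through the image of $o$. So the eigenvalue bound for $G_n$ gives $\sum_{p\sim o}\ip{c_o}{c_p}\ge-2\sqrt b\,\|c_o\|^2$. The last term of (\ref{e:q}) is therefore at least $(1-\sqrt b\,|\theta|)^2\|c_o\|^2$, and $\sqrt b\,|\theta|<1$.

By Lemma~\ref{l:expand}, mass transport and Cauchy--Schwarz,
\[
\ip{\xi_o}{u_o}=\sum_{S\ni o}\frac{\ip{F_S}{U_S}}{|S|}+\ip{g_o}{c_o}\le C'\sqrt{q(u)},
\]
with $C'$ independent of $r$. As $r\to\infty$, the left side tends to $1$ and the right side tends to $0$. This is a contradiction.\hfill$\Box$\medskip

Since $\frac d{ds}\cE(P_sf)=-2\|HP_sf\|^2$, the proposition gives, for admissible $G$ and $\|f\|_\infty\le1$,
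\begin{equation}\label{e:energy}
\cE(P_sf)\le e^{-2\gamma s}\cE(f)+Cn^3\mu(\Bad).
\end{equation}
Integrating $\frac d{ds}\Var(P_sf)=-2\cE(P_sf)$ up to time $n$ then gives
\begin{equation}\label{e:var}
\Var(f)\le\gamma^{-1}\cE(f)+Cn^4\mu(\Bad)+\Var(P_nf).
\end{equation}
It remains to show that $P_nf$, whose Dirichlet form is negligible, is nearly constant.

\subsubsection*{Estimates for the random graph}

Let $G$ be given by a uniform pairing of $D=kn$ half-edges. It is simple with probability bounded away from $0$, and given this it is a uniform regular graph. We use two results from the literature.

The first is Friedman's theorem~\cite{Friedman}, proved for the pairing model in~\cite{Bordenave}. For each $\epsilon>0$, with high probability the least eigenvalue of $G$ is at least $-2\sqrt b-\epsilon$.

The second is that for $\lambda<\lambda_R$, a uniform simple $k$-regular graph satisfies
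\begin{equation}\label{e:Z}
Z_{G,1}\ge1/n\qquad\hbox{with high probability.}
\end{equation}
This follows from~\cite[Theorem 1.4]{GSZ}. The sampler there makes $\lceil\ln^2n\rceil$ trials of annealed importance sampling, each accepted with probability at most $Z_{G,1}$, and returns a fixed configuration if all are rejected. The theorem says that with high probability its output is within $o(1)$ of $\mu_{G,1}$, which forces (\ref{e:Z}).

Write $\epsilon_n$ for any quantity bounded by $\exp(-e^{cj})$. This bound absorbs factors of the form $\exp(\ln^{O(1)}n)$.

\begin{lemma}\label{l:annealed}
Uniformly in $t\in[0,1]$:
\begin{enumerate}[a)]
\item $\E Z_{G,t}\le D+1$ and $\E\,w_{G,t}(\Bad)\le\epsilon_n$.
\item If $t\le t'\le2t$, $t'<1$ and $(t'-t)^2=O((1-t')/n)$, then $\E\sum_\sigma w_{G,t}(\sigma)^2/w_{G,t'}(\sigma)=O(n)$.
\item Given that $G$ is simple, with high probability $Z_{G,t}\ge n^{-4}$ for all $t$.
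\end{enumerate}
\end{lemma}

\begin{proof}
Pair $2h$ half-edges with given spins uniformly at random. The spins, read along the pairing, are independent Bernoulli variables with the empirical density, conditioned on their sum. The conditioning event has probability at least $1/(2h+1)$. Since $\theta<0$, we get
\begin{equation}\label{e:complete}
\E\prod_eK_t\le(2h+1)(1+t\theta\bar\phi^2)^h\le2h+1,
\end{equation}
where $\bar\phi$ is the empirical mean of $\phi$. This gives the first claim of a). For the second, expose the tree beyond one half-edge, apply (\ref{e:complete}) to the rest, and use Lemma~\ref{l:decay}b) and a union bound.

For b), note that $K_t^2/K_{t'}=K_{2t-t'}+(K_t-K_{t'})^2/K_{t'}\le K_{2t-t'}+O(1/n)$, and argue as in (\ref{e:complete}).

For c), reveal the edges in random order and let $G^i$ consist of the first $i$ of them. Then $Y_i=\E[Z_{G,1}\mid G^i]$ is a nonnegative martingale. The probability that it falls below $n^{-2}$ and ends at $1/n$ or above is at most $1/n$. So by (\ref{e:Z}), with high probability at least half of the orders have $\min_iY_i\ge n^{-2}$. By (\ref{e:complete}), $Y_i\le(D+1)Z_{G^i,1}$. Since $K_t=1-t+tK_1$, the number $Z_{G,t}$ is the mean of $Z_{G^i,1}$ over the order and over $i\sim{\rm Bin}(D/2,t)$. This proves c).
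\end{proof}

\subsubsection*{Rewiring the graph}

Let $G_0,G_1,\dots$ be the stationary reversible chain on pairings in which each step chooses two half-edges independently and uniformly and exchanges them. Put $\beta=1-4(D-1)/D^2$. Choose a constant $t_*>0$ so small that, for $t\le t_*$, path coupling gives spectral gap at least $1/2$ and mixing time $O(\ln n)$ on every $k$-regular multigraph. Choose $N=O(n)$ with $\beta^N\le t_*$.

Fix a target $t\in[0,\beta]\cup\{1\}$ and define
\[
t_i=\min(t,\beta)\,\beta^{N-i},\qquad w_i=w_{G_i,t_i},\qquad W_i(\sigma)=\E[w_{G_N,t}(\sigma)\mid G_i].
\]
For each $\sigma$, the sequence $W_i(\sigma)$ is a martingale that ends at the target weight. Let $a=\ln^An$, where we may assume $A\ge2$, and let $\Theta=e^{a^7}$.

\begin{lemma}\label{l:path}
\begin{enumerate}[a)]
\item With high probability $G_0,\dots,G_N$ are all admissible.
\item For each $i\le N$, $\ \E\,W_i(\{\sigma:W_i(\sigma)>\Theta w_i(\sigma)\})\le e^{-ca^2}$.
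\end{enumerate}
\end{lemma}

\begin{proof}
For a fixed unit vector $y$, one step changes $\ip y{A_Gy}$ by at most $C/n$ in mean absolute value. So if the eigenvalue condition fails at some time, then with conditional probability at least $1/2$ it fails, with $\epsilon_0/2$ in place of $\epsilon_0$, at the next multiple of $\lfloor cn\rfloor$. There are boundedly many such times, and Friedman's theorem applies at each.

Likewise, a ball with two cycles is witnessed by $O(R_n)$ edges, which survive $\sqrt n$ steps with probability $1-o(1)$. By a first moment count, such a ball is present at a given time with probability at most $n^{-1+o(1)}$. A union bound over $O(\sqrt n)$ times proves a).

For b), the \emph{type} of $(\sigma,G)$ is $(m,x)$, where $m=|\sigma|$ and $x$ counts the edges with both ends occupied. Let $\mathsf A_t(m,x)$ be the expected $w_{G,t}$-mass of a type, and let $\mathsf B_i(m,x)$ be its expected $W_i$-mass in $G_i$. By symmetry $W_i/w_i$ depends only on the type, and so it equals $\mathsf B_i/\mathsf A_{t_i}$. Reading the spins along the pairing as before,
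\[
\mathsf A_t(m,x)=\frac{\p({\rm Bin}(n,\pi_1)=m)}{\p({\rm Bin}(D,\pi_1)=km)}\ \mathsf p_t(m,x).
\]
Here $\mathsf p_t(m,x)$ is the probability that $D/2$ independent edges, each with the edge marginal of $\p_t$, have $km$ occupied ends and $x$ doubly occupied edges.

By (\ref{e:complete}), the values of $m$ with $|m-\pi_1n|>a\sqrt n$ carry mass at most $e^{-ca^2}$. For the other values the ratio of binomial probabilities is $e^{O(a^2)}$. Put $\bar x(t)=D\pi_1^2(1-t)/2$ and $v(t)=1+n(1-t)$. By Bernstein's inequality, $|x-\bar x(t)|\le\frac12a^3\sqrt{v(t)}$ outside a further $\mathsf A_t$-mass $e^{-ca^2}$.

By reversibility, $\mathsf B_i$ is obtained from $\mathsf A_t$ by $s=N-i$ steps of the chain. A step changes $x$ by at most one, and a direct count gives
\[
\E[x'\mid x]=\beta x+(1-\beta)\frac{km(km-1)}{2(D-1)} .
\]
The last fraction is $\bar x(0)+O(a\sqrt n)$. By Azuma's inequality, the value after $s$ steps is $\bar x(t\beta^s)+\beta^s(x-\bar x(t))+O(a\sqrt s)$, except with probability $e^{-ca^2}$. We also have $v(t_i)\ge\max(v(t),cs)$ and $\bar x(t_i)=\bar x(t\beta^s)+O(1)$. So outside $\mathsf B_i$-mass $e^{-ca^2}$,
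\[
|m-\pi_1n|\le a\sqrt n,\qquad|x-\bar x(t_i)|\le a^3\sqrt{v(t_i)} .
\]
Since $\bar x(t_i)\ge cv(t_i)$, the multinomial probability $\mathsf p_{t_i}$ of each such type is at least $e^{-Ca^6}$. As $\mathsf B_i\le D+1$, these types satisfy $\mathsf B_i/\mathsf A_{t_i}\le\Theta$.
\end{proof}

For a weight $w$ and configurations $\sigma,\tau$ that differ at one vertex, let $c_w(\sigma,\tau)=w(\sigma)w(\tau)/(w(\sigma)+w(\tau))$, read as $0$ if both weights vanish. With sums over unordered pairs, define
\[
\partial_w(f)=\sum c_w(\sigma,\tau)|f(\sigma)-f(\tau)|,\qquad\cE_w(f)=\sum c_w(\sigma,\tau)(f(\sigma)-f(\tau))^2 .
\]
For $w=w_{G,t}$ we have $\cE_w=Z_{G,t}\,\cE$. For a finite measure $\nu$, let $\Dev_\nu(f)=\min_y\sum_\sigma\nu(\sigma)|f(\sigma)-y|$. The next lemma is the usual trimming argument for expanders.

\begin{lemma}\label{l:trim}
Suppose that $\Dev_\nu(\one_B)\le\kappa\,\partial_w(\one_B)+\eta$ for all sets $B$. Then we can delete a set of $\nu$-mass at most $24\eta$ so that the remaining measure $\nu'$ satisfies $\Dev_{\nu'}(f)\le4\kappa\,\partial_w(f)$ for all $f$.
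\end{lemma}

\begin{proof}
Let $z$ be the total mass. If $z\le24\eta$, delete everything. Otherwise let $U$ maximize $\nu(U)-4\kappa\partial_w(\one_U)$ subject to $\nu(U)\le2z/3$. The maximum is nonnegative, and the hypothesis gives $\nu(U)\le2\kappa\partial_w(\one_U)+2\eta$. Hence $\nu(U)\le4\eta$.

If $\nu(B)\le z/2$, then $U\cup B$ also satisfies the constraint. By maximality and the subadditivity of $\partial_w$, we get $\nu(B\setminus U)\le4\kappa\partial_w(\one_B)$. Delete $U$ and integrate over the level sets of $f$.
\end{proof}

\begin{proposition}\label{p:core}
On the event $\mathcal G$ that $G_0,\dots,G_N$ are admissible, there is a set $\Omega$ such that $\E[W_N(\Omega^c);\mathcal G]\le e^{-ca^2}$ and
\[
\Dev_{W_N\one_\Omega}(f)\le8n\Theta\,\partial_{w_N}(f)\qquad\hbox{for all }f .
\]
\end{proposition}

\begin{proof}
For as long as the graphs are admissible, we construct sets $\Omega_i$, determined by $G_0,\dots,G_i$, such that $\nu_i=W_i\one_{\Omega_i}$ satisfies $\Dev_{\nu_i}\le8n\Theta\,\partial_{w_i}$. Since $t_0\le t_*$, we can take $\Omega_0=\{W_0\le\Theta w_0\}$.

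Given $\Omega_i$, let $\nu$ be $W_{i+1}$ restricted to $\Omega_i\cap\{W_{i+1}\le\Theta w_{i+1}\}$. Each possible step of the chain has probability at least $D^{-2}$, so $\nu\le D^2\nu_i$. For a set $B$, let $g=P_n\one_B$, using the dynamics of $w_{i+1}$. Then $\sum_\sigma w_{i+1}|g-\one_B|\le2n\,\partial_{w_{i+1}}(\one_B)$. Therefore
\[
\Dev_\nu(\one_B)\le2n\Theta\,\partial_{w_{i+1}}(\one_B)+8n\Theta D^2\,\partial_{w_i}(g).
\]
By Cauchy--Schwarz and (\ref{e:energy}),
\begin{align*}
\partial_{w_i}(g)^2&\le n\Big(\sum_\sigma\frac{w_i^2}{w_{i+1}}\Big)\cE_{w_{i+1}}(g)\\
&\le n\Big(\sum_\sigma\frac{w_i^2}{w_{i+1}}\Big)\Big(ne^{-2\gamma n}Z_{G_{i+1},t_{i+1}}+Cn^3w_{i+1}(\Bad)\Big).
\end{align*}
The final bound does not depend on $B$. One step changes at most two edges and $1-t_{i+1}\ge c/n$, so $w_{i+1}\ge cn^{-2}w_{G_i,t_{i+1}}$. By Lemma~\ref{l:annealed}a), b) and Cauchy--Schwarz, the square root of the bound has mean at most $\epsilon_n$.

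Lemma~\ref{l:trim}, with $\kappa=2n\Theta$, now gives $\Omega_{i+1}$ after deleting expected mass at most $\epsilon_n$. By the martingale property, $W_{i+1}(\Omega_i^c)$ has conditional mean $W_i(\Omega_i^c)$. So by Lemma~\ref{l:path}b), the expected excluded mass grows by at most $e^{-ca^2}+\epsilon_n$ at each of the $O(n)$ steps.
\end{proof}

We can now finish the proof. Let $G=G_N$, conditioned to be simple, and let $w=w_{G,t}=W_N$. By Lemmas~\ref{l:annealed} and~\ref{l:path}, Proposition~\ref{p:core} and Markov's inequality, with high probability $\mathcal G$ holds and
\[
n^{-4}\le Z_{G,t}\le n^3,\qquad w(\Bad)\le\epsilon_n,\qquad w(\Omega^c)\le e^{-ca^2}.
\]
This is true simultaneously for any prescribed set of at most $n$ targets $t$, since $\mathcal G$ does not depend on $t$.

Let $\|f\|_\infty\le1$ and $g=P_nf$. By (\ref{e:energy}) and Cauchy--Schwarz, $\partial_w(g)\le\epsilon_n$. If $t\le\beta$, then $w_N=w$, and Proposition~\ref{p:core} gives $\Dev_w(g)\le2w(\Omega^c)+\epsilon_n$.

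If $t=1$, then $w_N=w_{G,\beta}$ and one more comparison is needed. Let $\iota(\sigma)$ be the independent set obtained by emptying every occupied vertex that has an occupied neighbour. A configuration is determined by its image and its set of doubly occupied edges, and each such edge costs a factor at most $C/n$. Hence
\begin{equation}\label{e:iota}
w_{G,\beta}(\iota^{-1}(\tau))\le(1+C/n)^{D}\,w_{G,\beta}(\tau)\le Cw_{G,1}(\tau).
\end{equation}
Changing the spin at $v$ changes $\iota(\sigma)$ only at $v$ and its neighbours. Join the two images through their intersection by at most $k+1$ single-site moves. Each move has $c_w\ge c\,w(\iota(\sigma))$, and each arises from boundedly many pairs $(v,\iota(\sigma))$. Thus $\partial_{w_N}(g\circ\iota)\le C\partial_w(g)$. Applying Proposition~\ref{p:core} to $g\circ\iota$ gives the same bound on $\Dev_w(g)$.

In both cases $\Var(g)\le2\Dev_w(g)/Z_{G,t}\le e^{-ca^2}$. Substituting in (\ref{e:var}) proves (\ref{e:main}) for $\mu_{G,t}$ with $C=1/\gamma$. The case $t=1$ is Theorem~\ref{t:main}.\hfill$\Box$

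\section{Proof of Theorem~\ref{t:mix}}\label{s:cons}

For $\|f\|_\infty\le1$, inequality (\ref{e:main}) gives $\Var(P_sf)\le e^{-2s/C}+e^{-\ln^An}$. By Cauchy--Schwarz,
\begin{equation}\label{e:warm}
\|\nu P_s-\mu\|_{TV}^2\le\big(e^{-2s/C}+e^{-\ln^An}\big)\sum_\sigma\frac{\nu(\sigma)^2}{\mu(\sigma)} .
\end{equation}
This proves a).

For b), consider the unit vectors $F_s(\sigma)=(\sqrt{P_s(\sigma,\tau)})_\tau$. The relative entropy of $P_s(\sigma,\cdot)$ with respect to $\mu$, averaged over $\sigma\sim\mu$, is initially at most $n\ln2$. By reversibility and the inequality $(x-y)\ln(x/y)\ge4(\sqrt x-\sqrt y)^2$, it decreases at rate at least $4\cE(F_s)$. So for each $s_1$ there is $s\le s_1$ with $\cE(F_s)\le n/s_1$.

Apply (\ref{e:main}) to the inner product of $F_s$ with a vector of independent random signs, and average over the signs. By Hoeffding's inequality the squared supremum has mean $O(n)$. Hence $\Var(F_s)\le Cn/s_1+o(1)$. The total variation distance between $P_s(\sigma,\cdot)$ and $P_s(\sigma',\cdot)$ is at most the Euclidean distance between $F_s(\sigma)$ and $F_s(\sigma')$, and it decreases with $s$. Taking $s_1$ to be a large multiple of $n$ and using Markov's inequality proves b).

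For c), first run the dynamics of $\mu_{G,t_*}$ from the empty set for time $O(\ln n)$. Then raise $t$ from $t_*$ to $\beta$ in $\lceil\sqrt n\,\rceil$ stages, with $\sqrt{1-t}$ equally spaced, and run the dynamics for time $O(\ln n)$ at each stage. We proved (\ref{e:main}) for all these values of $t$ simultaneously. By Lemma~\ref{l:annealed}, with high probability all consecutive values $t<t'$ satisfy $\sum_\sigma\mu_{G,t}^2/\mu_{G,t'}\le n^{O(1)}$. So by (\ref{e:warm}) each stage adds at most $n^{-B-1}$ to the error.

Finally apply $\iota$ and run the hardcore dynamics. By (\ref{e:iota}) and $Z_{G,\beta}\ge cZ_{G,1}$, the image of $\mu_{G,\beta}$ under $\iota$ is at most $C\mu$, so a) applies.\hfill$\Box$

\subsubsection*{Sharpness of the threshold}

We recall the argument of~\cite{BKMP,MS}. Suppose that (\ref{e:main}) holds at some fugacity, with fixed $C$ and with $o(1)$ in place of $e^{-\ln^An}$. Let $\Lambda$ be the ball of radius $r$ about $v$, and let $P^\Lambda_s$ be the dynamics that updates only $\Lambda$. Then $E_\Lambda\sigma_v=E_\Lambda P_s^\Lambda\sigma_v$. Disagreements spread at bounded speed, so $\|P_s^\Lambda\sigma_v-P_s\sigma_v\|_\infty\le\delta(s,r)$, where $\delta(s,r)\to0$ as $r\to\infty$. Hence
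\[
\Var(E_\Lambda\sigma_v)^{1/2}\le e^{-s/C}+\delta(s,r)+o(1).
\]
If the hardcore measure converges locally in probability to $\p_1$, this implies non-reconstruction. Bhatnagar, Sly and Tetali~\cite{BST16} proved that convergence for large $k$, up to density $(2-o(1))\ln k/k$, which is about twice the density at $\lambda_R$. For large $k$, therefore, (\ref{e:main}) holds below $\lambda_R$ and fails from just above $\lambda_R$ up to that density.

\begin{thebibliography}{99}

\bibitem{BE} D. Bakry and M. \'Emery. Diffusions hypercontractives. \emph{S\'eminaire de Probabilit\'es XIX}, 1985.

\bibitem{BKMP} N. Berger, C. Kenyon, E. Mossel and Y. Peres. Glauber dynamics on trees and hyperbolic graphs. \emph{Probab. Theory Related Fields} 131, 2005.

\bibitem{BST} N. Bhatnagar, A. Sly and P. Tetali. Reconstruction threshold for the hardcore model. arXiv:1004.3531, 2010.

\bibitem{BST16} N. Bhatnagar, A. Sly and P. Tetali. Decay of correlations for the hardcore model on the $d$-regular random graph. \emph{Electron. J. Probab.} 21, 2016.

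\bibitem{Bordenave} C. Bordenave. A new proof of Friedman's second eigenvalue theorem and its extension to random lifts. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53, 2020.

\bibitem{BW} G. Brightwell and P. Winkler. A second threshold for the hard-core model on a Bethe lattice. \emph{Random Structures Algorithms} 24, 2004.

\bibitem{CCCYZ} X. Chen, Z. Chen, Z. Chen, Y. Yin and X. Zhang. Rapid mixing on random regular graphs beyond uniqueness. \emph{FOCS}, 2025.

\bibitem{Friedman} J. Friedman. A proof of Alon's second eigenvalue conjecture and related problems. \emph{Mem. Amer. Math. Soc.} 195, 2008.

\bibitem{GS} A. Galanis and D. \v Stefankovi\v c. Low-temperature sampling via equilibrium disagreements. arXiv:2611.08416, 2026.

\bibitem{GSZ} A. Galanis, D. \v Stefankovi\v c and X. Zhang. Simulated annealing and non-reconstruction for general spin systems on random regular graphs. arXiv:2612.35408, 2026.

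\bibitem{GZ} A. Galanis and X. Zhang. Sampling independent sets on random regular graphs throughout non-reconstruction. arXiv:2612.25081, 2026.

\bibitem{GJMPPS} A. G\"obel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins and L. Schiller. A simple proof of rapid mixing on random regular graphs beyond uniqueness. arXiv:2606.27545, 2026.

\bibitem{HJLWZ} Y. He, T. Jiang, Z. Lei, S. Wang and C. Zhang. Understanding simulated annealing: from weak Poincar\'e inequalities to a discrete optimal transport framework. arXiv:2605.05877, 2026.

\bibitem{HMRW} B. Huang, S. Mohanty, A. Rajaraman and D. X. Wu. Weak Poincar\'e inequalities, simulated annealing, and sampling from spherical spin glasses. \emph{STOC}, 2025.

\bibitem{KS} H. Kesten and B. P. Stigum. Additional limit theorems for indecomposable multidimensional Galton--Watson processes. \emph{Ann. Math. Statist.} 37, 1966.

\bibitem{KMRSZ} F. Krzakala, A. Montanari, F. Ricci-Tersenghi, G. Semerjian and L. Zdeborov\'a. Gibbs states and the set of solutions of random constraint satisfaction problems. \emph{Proc. Natl. Acad. Sci.} 104, 2007.

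\bibitem{MSW} F. Martinelli, A. Sinclair and D. Weitz. Glauber dynamics on trees: boundary conditions and mixing time. \emph{Comm. Math. Phys.} 250, 2004.

\bibitem{MM} M. M\'ezard and A. Montanari. Reconstruction on trees and spin glass transition. \emph{J. Stat. Phys.} 124, 2006.

\bibitem{MS} A. Montanari and G. Semerjian. Rigorous inequalities between length and time scales in glassy systems. \emph{J. Stat. Phys.} 125, 2006.

\bibitem{Mossel} E. Mossel. Reconstruction on trees: beating the second eigenvalue. \emph{Ann. Appl. Probab.} 11, 2001.

\bibitem{SZ} A. Sly and Y. Zhang. The Glauber dynamics of colorings on trees is rapidly mixing throughout the nonreconstruction regime. \emph{Ann. Appl. Probab.} 27, 2017.

\end{thebibliography}

\end{document}
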